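# Sylvester–Gallai rank bounds in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Sylvester–Gallai rank function of Saxena and Seshadhri over every field, up to an absolute constant. It is Θ(k) in characteristic 0 and Θ(k(1+log_p(m/k))) in characteristic p. We also prove the sharp-order fractional Sylvester–Gallai theorem over every field, and Kelly's theorem in characteristic p for sets of at most cp points. The starting point is Abe's method of finding double points of line arrangements by restricting logarithmic derivations to a line.

## 1. Introduction

Let S be a finite set of points in a projective space over a field 𝔽. Its *rank* is the dimension of its linear span. Two distinct points of S are *partners* if their line contains a third point of S. A subset of S is *elementary* if it is independent and its span contains no other point of S.

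Saxena and Seshadhri [SS] defined SG_k(𝔽,m) as the largest rank of a set of at most m points with no elementary k-subset. They showed that it controls the rank of depth-3 polynomial identities. They left its order of magnitude open for general fields.

### Previous results

- **Elementary sets.** Hansen [Ha] and Bonnice–Edelstein [BE] proved SG_k(ℝ,m) ≤ 2(k−1). Over every field, SG_k(𝔽,m) ≤ 9k log₂m [SS]. Over ℂ, the known bounds independent of m are exponential in k [DSW, GK]. Geelen and Kroeker [GK] proved SG_k(ℂ,m) < 4^{k−1} and conjectured the bound 3(k−1).

- **Fractional theorems.** Suppose each of n points has at least δn partners. Over ℂ the rank is O(1/δ) [DSW], improving [BDWY]; see [KL] for recent refinements. Over every field it is O(δ⁻¹log₂n) [DS]. Over the prime field 𝔽_p it is at most poly(p/δ)+O(δ⁻¹log_p n) [BDSS]. For n ≤ p, these last two results give nothing better than O(log n), even for fixed δ.

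- **Kelly's theorem.** A complex set in which all pairs are partners is coplanar [Ke]. To my knowledge, in characteristic p this was available only by transfer from characteristic 0, with p extremely large in terms of n. The recent Szemerédi–Trotter theorem for arbitrary fields [Le, MX] gives no nontrivial bound on the number of three-point lines.

### New results

Put λ(t) = 1+log_p max(t,1) in characteristic p>0, and λ(t) = 1 in characteristic 0. The letters c and C denote positive absolute constants, which may change from line to line.

**Theorem A.** For every field 𝔽 and all m ≥ k ≥ 2,
$$c\,k\,\lambda(m/k)\le \mathrm{SG}_k(\mathbb F,m)\le C\,k\,\lambda(m/k).$$

Over ℂ this replaces an exponential bound by a linear one, proving the Geelen–Kroeker conjecture up to the value of the constant.

By [SS], a simple minimal ΣΠΣ(k,d) identity over a field with more than d elements has rank at most 2k²+k·SG_k(𝔽,d). Extending the field if necessary, we get the bound O(k²λ(d)) over every field. In particular, the O(k²) bound proved in [SS] over ℝ holds in characteristic 0 and whenever p ≥ d.

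**Theorem B.** Over any field, if each of n points has at least δn partners, then the rank is at most Cδ⁻¹λ(δn).

Direct sums of equal lines, and of equal projective spaces over 𝔽_p, show that this is sharp up to C.

**Theorem C.** In characteristic p>0, a set of at most cp points with no two-point line is coplanar.

The linear threshold is optimal for every p ≡ 1 (mod 3). To see this, take nine vectors v ∈ 𝔽_p³ representing the Hesse configuration. The 9p points (v,t), with t ∈ 𝔽_p, have rank 4 and no two-point line.

**Corollary D (two-query locally correctable codes).** Let v₁,…,v_n be vectors over any field, with repetitions allowed. Suppose that for every i there are at least δn disjoint pairs {j,k} with v_i ∈ span(v_j,v_k). Then the vectors have rank at most Cδ⁻²λ(n).

For fixed δ, this removes the poly(p) term from the code bound of [BDSS] and extends it to all fields. I do not claim that δ⁻² is optimal.

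### Method

Abe [Ab] finds double points as follows. Freeness supplies a logarithmic derivation of low degree, which he restricts to a line by Ziegler's exact sequence [Zi]. If the line has no double point, the restriction must satisfy multiple-vanishing conditions that its degree does not allow. He notes that the last step fails in characteristic p.

We keep this argument with two changes. We replace freeness by a Hilbert function count, in the spirit of Yoshinaga [Yo]. We also impose high multiplicities and use a Wronskian (compare [WY]), which excludes derivations of degree below p. This controls configurations that are small relative to p (§3). An entropy argument (§4) and a density increment (§5) then remove the size restriction.

Apart from textbook facts, the proofs use one external result.

**Correlation bound** (Huh–Schröter–Wang [HSW]). Choose a basis B of a matroid with probability proportional to the product of given positive weights of its elements. For x ≠ y,
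$$\Pr(x,y\in B)\Pr(x,y\notin B)\le 2\Pr(x\in B,y\notin B)\Pr(x\notin B,y\in B).$$
Consequently Pr(x,y ∈ B) ≤ 2 Pr(x ∈ B) Pr(y ∈ B).

## 2. Conventions

For the upper bounds we may assume that 𝔽 is algebraically closed. The only property of p that we use is that 1,…,p−1 are nonzero in 𝔽. In characteristic 0 we therefore run the proofs with an arbitrary integer p ≥ 2 and the corresponding function λ. At the end we take p so large that λ ≤ 2 on the relevant range.

Points, lines and planes are subspaces of dimension 1, 2 and 3 of a finite-dimensional vector space V. For a point set X and a subspace W, the sets X∩W and X∖W consist of the points of X inside and outside W. Sums over L run over the lines spanned by the point set. For a weight function μ on X, write μ(W) for the weight of X∩W and |μ| for the total weight. The *density* of μ is
$$\rho=\max_{W\ne0}\mu(W)/\dim W .$$

A *configuration* (X,μ,π) consists of a finite point set X, positive weights μ, and a symmetric function π ≥ 0 on X³. We require that π be supported on triples of distinct collinear points, and that
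$$\pi(x,y):=\sum_z\pi(x,y,z)\le\mu(x)\mu(y).\tag{1}$$
Put π(x) = Σ_y π(x,y) and |π| = Σ_x π(x). Then |π| ≤ |μ|². We call sums of values of π *mass*.

Every point set has a *standard configuration*: μ = 1, and π = 1/(k−2) on the triples of distinct points of a k-point line. There π(x) is the number of partners of x.

## 3. Restricting derivations to a line

Let X span V, with dim V = m ≥ 3. Choose a vector v_x spanning each x ∈ X, and positive integer multiplicities a(x).

Given linear forms ℓ_x in a polynomial ring R, consider the graded map
$$R\otimes V^*\longrightarrow\bigoplus_{x\in X}R/(\ell_x^{a(x)}),\qquad \theta\mapsto(\theta(v_x))_x.\tag{2}$$
When R = Sym V and ℓ_x = v_x, its kernel is the usual module of logarithmic derivations of a multiarrangement.

Suppose R has two variables and the ℓ_x are pairwise non-proportional. The target has projective dimension 1 and R has global dimension 2, so the kernel is free. The cokernel has finite length, because at most one ℓ_x vanishes at each point of ℙ¹. Comparing Hilbert polynomials shows that the degrees of a homogeneous basis of the kernel, called the *exponents*, sum to |a|. These remarks also apply when dim V = 2.

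For a line L, apply this to X∩L ⊂ L, with R = Sym L and ℓ_x = v_x. Let e₁,e₂ be the exponents, and let q_L be the length of the cokernel. Put h(t) = (t+1)(t+2)/2, so that
$$h(t-d)=h(t)-d(t+\tfrac32)+\tfrac12d^2.\tag{3}$$
Summing Hilbert functions up to a large degree and using (3) gives
$$e_1+e_2=a(L),\qquad 2q_L=e_1^2+e_2^2-\sum_{x\in X\cap L}a(x)^2.\tag{4}$$

Let x_L be a point of maximum weight in X∩L. Let σ_L(a) be the sum of a(x)a(y) over the unordered pairs of distinct points of X∩L that avoid x_L.

**Lemma 1.** We have 2q_L ≥ a(L)²/2 − Σ_{x∈X∩L} a(x)², and 2q_L ≥ σ_L(a).

*Proof.* The first bound is immediate from (4). For the second, put b = a(x_L), b′ = a(L)−b and σ = σ_L(a). Then (4) says q_L = σ+bb′−e₁e₂.

Take a nonzero functional on L that kills x_L, and multiply it by the product of the ℓ_x^{a(x)} over the other points of X∩L. The result lies in the kernel, so min(e₁,e₂) ≤ b′.

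If b′ ≤ b, this gives e₁e₂ ≤ bb′, and so q_L ≥ σ. If b′ > b, then e₁e₂ ≤ (b+b′)²/4 gives q_L ≥ σ−(b′−b)²/4. In this case 2σ ≥ b′²−bb′ ≥ (b′−b)², so q_L ≥ σ/2. ∎

Now choose a generic linear map from V to the linear forms of R = 𝔽[u,v,w], and let ℓ_x be the image of v_x. Independent sets of at most three points of X remain independent. Thus the lines ℓ_x = 0 in ℙ² are distinct, and their intersection points correspond to the lines L spanned by X. Choose coordinates so that w = 0 avoids these intersection points.

Let D be the kernel of (2) over R. Let D̄ be the kernel of (2) over R/(w), and let d₁,…,d_m be its exponents.

**Lemma 2 (restriction).** Σ_j d_j² ≥ Σ_x a(x)² + 2Σ_L q_L.

*Proof.* Since w is coprime to every ℓ_x, the sequence 0 → D(−1) → D → D̄ is exact, where the first map is multiplication by w. Hence, for large t,
$$\dim D_t\le\sum_{s\le t}\dim\bar D_s=\sum_jh(t-d_j).$$

The cokernel of (2), as a sheaf on ℙ², is supported at the intersection points. At the point corresponding to L, only the summands with x ∈ L survive, and the map factors through the surjection V* → L*. In affine coordinates centred at that point, it is the map defining q_L. So the local length is q_L, and for large t,
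$$\dim D_t=m\,h(t)-\sum_x\big(h(t)-h(t-a(x))\big)+\sum_Lq_L.$$
Compare the two displays using (3) and Σd_j = |a|. ∎

**Lemma 3 (no derivations of low degree).** Let ν be positive weights on X of density at most 1, with |ν| = m. Put a(x) = ⌈pν(x)⌉+m−1. Then d_j ≥ p for all j, and
$$\sum_xa(x)^2+2\sum_Lq_L\le |a|^2/m+m^2|X|^2.\tag{5}$$

*Proof.* Suppose 0 ≠ θ ∈ D̄ has degree d<p. Dehomogenize so that the ℓ_x have distinct finite roots t_x. Then θ is a linear map from V to the polynomials in one variable of degree at most d. Let W be its kernel and s ≥ 1 its rank.

The image has a basis of monic polynomials with distinct degrees k₁,…,k_s < p. Their Wronskian has degree at most sd. It is nonzero, because its leading coefficient is ∏_{i<j}(k_j−k_i) ≠ 0.

For x ∉ W, the polynomial θ(v_x) is nonzero and vanishes to order at least a(x) at t_x. Including it in a basis of the image shows that the Wronskian vanishes at t_x to order at least a(x)−s+1 ≥ pν(x). Therefore
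$$sd\ge p\,\nu(X\setminus W)\ge p(m-\dim W)=ps,$$
a contradiction.

So the numbers d_j−p are nonnegative, and their sum is |a|−mp ≤ m|X|. Hence
$$\sum d_j^2-|a|^2/m\le\sum(d_j-p)^2\le m^2|X|^2.$$
Lemma 2 now gives (5). ∎

**Proposition 4.**

(a) Let S be a set of n points of rank m ≥ 3, with |S∩W| ≤ (n/m) dim W for all W. Put k_L = |S∩L|. Then
$$\sum_Lk_L\ge(1-2/m)n^2+n-2n^4/p^2.$$

(b) A configuration of density at most 1 and rank at most m, with at most p/m points, has |π| ≤ 18m.

*Proof.* (a) Take ν = m/n in Lemma 3. Then a is a constant, at least pm/n. Divide (5) by a² and use Lemma 1 to get
$$n+\tfrac12\sum k_L(k_L-2)\le n^2/m+n^4/p^2.$$
Now use Σk_L(k_L−1) = n(n−1).

(b) We may assume that the rank equals m and that X spans V. If m ≤ 2, then |π| ≤ |μ|² ≤ 2m. So let m ≥ 3.

Increase μ to a maximal weight function ν of density at most 1. By maximality, every point lies in a subspace W with ν(W) = dim W. Sums of such subspaces have the same property, because ν(W+W′) ≥ ν(W)+ν(W′)−ν(W∩W′). Thus |ν| = m.

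In Lemma 3 we have |a| ≤ (m+1)p, so (5) gives 2Σq_L ≤ 3mp². Every triple on L contains a pair avoiding x_L. By (1) and Lemma 1, the mass on L is therefore at most 6σ_L(a)/p² ≤ 12q_L/p². Sum over L. ∎

In characteristic 0, letting p → ∞ in (a) recovers the inequalities of Langer [La] and de Borbon–Panov [dBP].

## 4. Dense configurations

**Proposition 5.** For each δ ∈ (0,1] there is a constant C(δ), independent of the field, with the following property. Every nonempty configuration of density ρ with |π| ≥ δ|μ|² satisfies |μ|/ρ ≤ C(δ)λ(|X|).

*Proof.* Divide μ by |μ| and π by |μ|², so that μ is a probability measure. Put r = 1/ρ. Set
$$m=\lceil300/\delta\rceil,\qquad \beta=\frac{\delta}{20m},\qquad \kappa=\frac{\delta p}{20m^2}.$$
We may assume r ≥ 2m². Call x *κ-light over* a subspace U if x ∉ U and μ(x) ≤ μ((U+x)∖U)/κ.

Sample x₁,…,x_m independently from μ. Let β₀ be the probability that x₁ is κ-light over the span of the other samples. Steps 1 and 2 show that β₀ ≥ β.

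**Step 1: a sample is often rare in its own span.** Let I be the event that the samples are linearly independent, and let F be their span. Given I and F, the set B = {x₁,…,x_m} is a μ-weighted random basis of X∩F. Write Pr_F for this conditional law, and put ν_F(x) = Pr_F(x ∈ B). Then |ν_F| = m, and ν_F has density at most 1.

For distinct points x,y of X on a line L ⊂ F, the sets completing {x,y} to a basis depend only on L. So Pr_F(x,y ∈ B) = c_F(L)μ(x)μ(y) for some number c_F(L). Define π_F = c_F(L)π on the triples of each line L ⊂ F. By (1) and the correlation bound,
$$\pi_F(x,y)\le{\Pr}_F(x,y\in B)\le2\nu_F(x)\nu_F(y),\qquad \pi_F(x)\le m\,\nu_F(x).$$

Let Q_F = {x : ν_F(x) ≥ m²/p}. This set has at most p/m points. Proposition 4(b), applied to (Q_F,ν_F,π_F/2), bounds the π_F-mass inside Q_F by 36m. Hence
$$|\pi_F|\le36m+3m\,\nu_F(F\setminus Q_F)=36m+3m^2{\Pr}_F(x_1\notin Q_F).$$

For x ≠ y we have Pr(I | x₁=x, x₂=y) ≥ 1−m²/r ≥ 1/2. Therefore
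$$\mathbb E\big[1_I|\pi_F|\big]=\sum_{x,y,z}\pi(x,y,z)\frac{\Pr(I,\ x,y\in B)}{\mu(x)\mu(y)}\ge\frac{\delta m(m-1)}2\ge0.49\,\delta m^2.$$
Since 36m ≤ 0.12δm², it follows that
$$\Pr(I,\ x_1\notin Q_F)\ge\delta/10.\tag{6}$$

**Step 2: rare points give light points.** On I, draw a second ordered basis (x′₁,…,x′_m) from Pr_F, conditionally independently of the first. Let C_i be the set of points of X∩F outside the span of {x_j : j ≠ i}.

Call i *valid* if swapping x_i and x′₁ leaves both tuples bases. By the symmetric exchange property, some i is valid, and then x′₁ ∈ C_i.

On the event that i is valid, the swap is a measure-preserving involution that leaves C_i unchanged. So the event that i is valid and μ(x′₁) ≤ μ(C_i)/κ has probability at most β₀.

If none of these m events occurs, then x′₁ ∈ C_i and μ(x′₁) > μ(C_i)/κ for some i. There are at most mκ points with this property, and they are determined by the first basis. Any given point outside Q_F equals x′₁ with conditional probability less than m/p. Thus (6), applied to x′₁, gives
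$$\delta/10\le m\beta_0+\kappa m^2/p=m\beta_0+\delta/20.$$
So β₀ ≥ β.

If κ<2, we use a simpler statement instead. Triples (x,y,z) with μ(x) ≤ μ(z) carry mass at least δ/2, and in each of them x is 2-light over y. By (1), one random point is 2-light over another with probability at least δ/2 ≥ β.

Put κ′ = max(2,κ), so that log κ′ ≥ c(δ) log p. In both cases we have a random subspace U, spanned by fewer than m samples, over which a fresh sample is κ′-light with probability at least β.

**Step 3: entropy.** Let t = ⌊βr/(4m²)⌋. Take independent copies U₁,…,U_t of U, let T be their sum, and take a fresh sample x. Call j *good* if U_j ∩ (U₁+…+U_{j−1}) = 0.

Each sample lies in the span of the earlier samples with probability at most tm/r. So j fails to be good with probability at most β/4, and Pr(x ∈ T) ≤ β/4. Hence, for each j,
$$\Pr(j\text{ is good},\ x\notin T,\ x\text{ is }\kappa'\text{-light over }U_j)\ge\beta/2.\tag{7}$$

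Fix the U_j, and condition on x ∉ T. Write V = V₀ ⊕ ⊕_{j good}U_j. Fix a representative vector for each point of V₀, and represent x by the vector whose V₀-component is such a representative. Knowing U_j+x is then equivalent to knowing all components of this vector except the one in U_j. The chain rule for entropy gives
$$\sum_{j\text{ good}}H(x\mid U_j+x)\le H(x)\le\log|X|.$$

All points of (U_j+x)∖U_j lie outside T. So the j-th term is the conditional expectation of the nonnegative quantity log(μ((U_j+x)∖U_j)/μ(x)). Multiply by μ(X∖T) ≤ 1, average over the U_j, and use (7). This gives
$$t\,(\beta/2)\log\kappa'\le\log|X|,$$
and hence r ≤ C(δ)λ(|X|). ∎

## 5. Reduction to the dense case

We will need Proposition 5 for only one absolute value of δ. This is what makes the final bounds uniform in all parameters.

For Δ ≥ 1, a *Δ-system* is a nonempty configuration satisfying
$$\mu(x)\ge1\ \text{ and }\ \pi(x)\le\Delta\mu(x)\ \text{ for all }x,\qquad|\pi|\ge\Delta|\mu|/2.$$

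We use the following *regularization*. If μ ≥ 1 and |π| ≥ Δ|μ|, then replacing μ(x) by max(μ(x),π(x)/Δ) produces a Δ-system. Indeed, the new total weight is at most |μ|+|π|/Δ ≤ 2|π|/Δ.

Fix α = 1/1536, η = α²/4 and γ = η³/16.

**Lemma 6.** Given a Δ-system of total weight n and density ρ ≤ γ²Δ/8, at least one of the following exists:

(a) a 16Δ-system of density at most 8ρ and total weight at most 4n;

(b) a configuration with weights at least 1, density at most 2ρ, total weight at most Δ/η, and mass at least ηΔ².

*Proof.* For w ∈ X, put g_w(x) = π(w,x)/(μ(w)μ(x)) ∈ [0,1]. A subspace W partitions X into *classes* according to the value of W+x. Enlarging W coarsens this partition.

Let f_w^W be the function obtained by averaging g_w over each class with respect to μ. With norms taken in L²(μ), define
$$\Phi(W)=\sum_w\mu(w)\,\|f_w^W\|^2.$$
Then 0 ≤ Φ ≤ |π| ≤ Δn, and Φ does not increase when W is enlarged.

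**Choice of W.** We add Φ to a potential of the kind used in [KL]. Choose W to maximize
$$\mu(W)-2\rho\dim W-\frac{2\rho}{\gamma\Delta^2}\Phi(W),$$
which takes only finitely many values. Comparing W with larger subspaces gives
$$\mu(W'\setminus W)\le2\rho\dim(W'/W)\quad(W'\supseteq W),\tag{8}$$
$$\Phi(W)-\Phi(W+y)\le\gamma\Delta^2\quad(y\in X).\tag{9}$$
Comparing W with 0, and using μ(W) ≤ ρ dim W, gives μ(W) ≤ 2ρn/(γΔ).

Call a collinear triple *degenerate* if it does not project to three distinct points of V/W. Such a triple either has a point in W or lies in a single class outside W. By (8), the classes outside W have weight at most 2ρ. So the degenerate triples have mass at most
$$3\Delta\mu(W)+2\rho n\le8\rho n/\gamma\le\gamma\Delta n.\tag{10}$$

Push the weights on X∖W, and the mass on nondegenerate triples, forward to V/W. This gives a configuration (X̄,μ̄,π̄) of density at most 2ρ, with μ̄ ≥ 1 and π̄(x) ≤ Δμ̄(x).

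**Case 1: Φ(W) ≤ αΔn.** For classes A,B outside W we have π̄(A,B) ≤ μ(B)Σ_{w∈A}μ(w)f_w^W(B). By Cauchy–Schwarz,
$$\sum_{A,B}\frac{\bar\pi(A,B)^2}{\mu(A)\mu(B)}\le\Phi(W).$$

Delete every triple containing a pair with π̄(A,B) > μ(A)μ(B)/64. This removes mass at most 3·64·Φ(W) ≤ Δn/8. By (10), mass at least Δn/4 remains.

Multiply the remaining mass by 64. Condition (1) still holds, the total mass is at least 16Δn, and the mass at each point x is at most 64Δμ̄(x). Regularizing with parameter 16Δ multiplies each weight by at most 4. This gives (a).

**Case 2: Φ(W) > αΔn.** Write f_w = f_w^W. We first show that f_w varies little along triples.

Fix y and w, and put u = f_w − f_w^{W+y}. If π(x,y,z)>0, then W+y+x = W+y+z, so f_w(x)−f_w(z) = u(x)−u(z). By (1),
$$\sum_{x,z}\pi(x,y,z)(f_w(x)-f_w(z))^2\le4\sum_x\pi(x,y)u(x)^2\le4\mu(y)\|u\|^2.$$
By Pythagoras, ‖u‖² = ‖f_w‖² − ‖f_w^{W+y}‖². Summing over y and w and using (9), we get
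$$\sum_{w,x,y,z}\mu(w)\pi(x,y,z)(f_w(x)-f_w(z))^2\le4\gamma\Delta^2n.\tag{11}$$

Next put φ(x) = Σ_w μ(w)f_w(x)² and d(x) = Σ_w μ(w)f_w(x). Both are constant on classes, and d is the class average of π(x)/μ(x). Thus φ ≤ d ≤ Δ, and
$$\sum_x\pi(x)\varphi(x)=\sum_x\mu(x)d(x)\varphi(x)\ge\sum_x\mu(x)\varphi(x)^2\ge\Phi(W)^2/n\ge4\eta\Delta^2n.$$

Give the quadruple (w,x,y,z) the measure μ(w)π(x,y,z). The left side of the last display is the integral of f_w(x)². Quadruples with f_w(x)<2η contribute at most 2ηΣ_xπ(x)d(x) ≤ 2ηΔ²n to it. Since f_w ≤ 1, the quadruples with f_w(x) ≥ 2η have measure at least 2ηΔ²n. We discard two kinds of them.

- Those with f_w(y)<η or f_w(z)<η. By (11), they have measure at most 8γΔ²n/η² = ηΔ²n/2.
- Those whose triple is degenerate. For each x, the points w with f_w(x) ≥ 2η have weight at most Δ/(2η). By (10), these quadruples have measure at most γΔ²n/(2η) ≤ ηΔ²n/2.

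So for some w, the set Y = {x : f_w(x) ≥ η} contains nondegenerate triples of mass at least ηΔ². This set is a union of classes, and μ(Y) ≤ η⁻¹Σ_xμ(x)g_w(x) ≤ Δ/η. Restricting (X̄,μ̄,π̄) to the image of Y∖W gives (b). ∎

**Theorem 7.** Every Δ-system has density at least cΔ/λ(Δ).

*Proof.* We may assume that the density ρ is at most γ²Δ/8. Apply Lemma 6 repeatedly. Outcome (a) preserves the hypothesis of the lemma and multiplies Δ/|μ| by at least 4. Every Δ-system has Δ ≤ 2|μ|, because |π| ≤ |μ|². So outcome (b) occurs after some number j ≥ 0 of steps of type (a).

Put Δ_j = 16^jΔ. The resulting configuration (X′,μ′,π′) has density at most 2·8^jρ and at most Δ_j/η points. It also satisfies |π′| ≥ η³|μ′|² and |μ′| ≥ √η Δ_j. Proposition 5 with δ = η³ gives
$$2^j\Delta/\rho\le C\lambda(16^j\Delta)\le C(1+4j)\lambda(\Delta).$$
Since (1+4j)/2^j is bounded, the theorem follows. ∎

## 6. Proofs of Theorem B and Corollary D

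**Proposition 8.** Let (X,μ,π) be a configuration with μ ≥ 1. Let Δ>0 and G = {x : π(x) ≥ Δμ(x)}. Then some subspace W satisfies
$$\dim W\le C\lambda(\Delta)|\mu|/\Delta,\qquad\mu(G\setminus W)\le\mu(X\setminus W)/16.$$
In particular, if G = X, then W contains X.

*Proof.* If Δ<96, take the span of X. Otherwise put Δ₀ = Δ/96.

Let b(x) = Δμ(x)/π(x) for x ∈ G, and b(x) = 0 elsewhere. Multiply π(x,y,z) by (b(x)+b(y)+b(z))/3, which is at most 1. The new π satisfies (1), has |π| ≤ Δ|μ|, and has π(x) ≥ Δμ(x)/3 on G. Put μ₀(x) = μ(x)+π(x)/Δ₀, so that |μ₀| ≤ 97|μ|.

Start with W = 0. Write Y = X∖W, and let π_Y be the restriction of π to Y³. As long as μ(G∩Y) > μ(Y)/16, enlarge W in one of two ways.

Suppose |π_Y| ≥ Δ₀μ(Y). Regularize (Y,μ,π_Y) with parameter Δ₀; the new weights are at most μ₀. Theorem 7 gives U ≠ 0 with μ₀(Y∩U) ≥ cΔ dim U/λ(Δ). Replace W by W+U.

Suppose instead that |π_Y| < Δ₀μ(Y). Then some x ∈ G∩Y has π_Y(x) ≤ 16Δ₀μ(x) = Δμ(x)/6. So the triples (x,y,z) with y or z in W have mass at least Δμ(x)/6. By symmetry, those with y ∈ W have mass at least Δμ(x)/12. In each of them z ∈ (W+x)∖W, so (1) gives μ((W+x)∖W) ≥ Δ/12. Replace W by W+x.

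Each step absorbs μ₀-weight at least cΔ/λ(Δ) per added dimension. The dimension bound follows. ∎

**Proof of Theorem B.** Apply Proposition 8 to the standard configuration with Δ = δn. ∎

**Proof of Corollary D.** It suffices to show that any subspace W missing some v_i can be enlarged so as to absorb at least cδ²n/λ(n) new indices per added dimension.

Work in V/W. Let X be the set of points spanned by the nonzero images of the v_i, and let μ count multiplicities. If some μ(x) ≥ δn/4, add x to W.

Otherwise, each x ∈ X has at least 3δn/4 disjoint index pairs giving points y,z such that x,y,z are distinct and collinear. Collect the points of X in increasing order of weight to form a set A with δn/4 ≤ μ(A) ≤ δn/2. Each x ∈ A keeps at least δn/4 pairs that avoid A.

On a line L containing such a pair, we can choose the heaviest point x_L outside A. Each pair for x on L has a member that is neither x nor x_L. Counting the pairs for x with weight μ(x), and summing over x ∈ A, gives
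$$(\delta n/4)^2\le2\sum_L\sigma_L(\mu).$$

Put π(x,y,z) = μ(x)μ(y)μ(z)/μ(L) on the triples of distinct points of each line L. This satisfies (1). Two points other than x_L carry at most 2/3 of μ(L), so the mass on L is at least 2σ_L(μ)/3. Hence |π| ≥ δ²n²/48.

Let Δ = δ²n/144, and repeatedly delete any point whose current mass is less than Δμ(x). The total mass lost is less than 3Δn ≤ |π|, so a nonempty set Y survives. By Proposition 8, Y has rank at most Cλ(n)μ(Y)/Δ. Add its span to W. ∎

## 7. Proof of Theorem A

**Lower bound.** A set of k−1 independent points has no elementary k-subset. This suffices in characteristic 0, and also when m<2k.

Otherwise put d = 1+⌊log_p(m/(2k))⌋, and take the direct sum of k−1 copies of ℙ^{d−1}(𝔽_p). It has at most m points and rank (k−1)d ≥ (k−1)λ(m/k)/3. Among any k of its points, two lie in the same copy and so are partners.

**Upper bound.** Let S have n ≥ 1 points and span V. We construct an elementary set of some size t ≥ 1 such that
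$$\dim V\le C\,t\,\lambda(n/t).\tag{12}$$
This suffices. Subsets of elementary sets are elementary, so t<k if S has no elementary k-subset. For n ≤ m we then have tλ(n/t) ≤ kλ(m/k)+t log₂(k/t) ≤ 2kλ(m/k).

**Layers.** Put ρ_i = n/2^{i−1} and W₀ = 0. Choose W_i ⊇ W_{i−1} to maximize |S∩W_i| − ρ_{i+1} dim W_i. Then W_h = V once ρ_{h+1}<1. Put
$$S_i=S\cap(W_i\setminus W_{i-1}),\qquad n_i=|S_i|,\qquad r_i=\dim W_i/W_{i-1}.$$
Maximality, together with ρ₁ = n, gives
$$r_i\le2n_i/\rho_i,\qquad |S\cap(U\setminus W_{i-1})|\le\rho_i\dim(U/W_{i-1})\quad(U\supseteq W_{i-1}).\tag{13}$$

**Greedy construction.** We build an elementary set E in stages i = h,h−1,…,1, starting from the empty set. Let F denote the current span of E.

In stage i, call z ∈ S_i∖E *available* if E∪{z} is elementary and is independent modulo W_{i−1}. Skip the stage if n_i = 0. Otherwise, as long as at least n_i/2 points are available, add an available point that makes the fewest available points unavailable. Let t_i be the number of points added in stage i.

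We claim that
$$r_i\le C\,t_i\lambda(n_i/t_i)+8\sum_{j>i}2^{i-j}t_j,\tag{14}$$
where the first term is 0 if t_i = 0. Summing over i and using concavity of the logarithm gives (12) with t = Σt_i.

**Proof of (14).** The set T = S∩((F+W_i)∖W_i) does not change during stage i. For j>i, the points chosen before stage j are independent modulo W_j. So T∩S_j lies in the span of W_{j−1} and the t_j points of stage j. By (13),
$$|T|\le\sum_{j>i}\rho_jt_j.$$
If |T| ≥ n_i/4, then (14) follows from (13). Assume now that |T| < n_i/4.

At the start of stage i we have F∩W_i = 0. If z ∈ S_i is unavailable at that time, then F+z contains a point y ∈ T outside F, and z = (F+y)∩W_i is determined by y. Thus more than 3n_i/4 points are available at the start.

It follows that t_i ≥ 1, and that some step makes at least 2Δ points unavailable, where Δ = n_i/(8t_i). Consider the moment just before this step. At least n_i/2 points x are available. By the greedy rule, adding any one of them would make at least 2Δ available points z unavailable. Each such z is of one of two kinds:

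1. z ∈ F+W_{i−1}+x;
2. E∪{x,z} is independent modulo W_{i−1}, but its span contains a further point y of S.

Group the available points x by the value of F+W_{i−1}+x. At most 8t_i groups have size at least Δ. Since dim(F∩W_i) ≤ t_i, these groups together lie in a subspace of dimension at most 9t_i over W_{i−1}. If they contain at least n_i/4 points, then (13) gives r_i ≤ 72t_i, and we are done.

Otherwise at least n_i/4 available points x each have at least Δ points z of the second kind. The further point y lies in S_i∪T. It lies in neither F+x nor F+z, because x and z are available.

Let X be the image of (S_i∪T)∖F in V/F. It has at most 2n_i points, and available points have distinct images. So at least n_i/4 available points map to distinct points having at least Δ partners in X.

Apply Proposition 8 to the standard configuration on X. It gives U ⊇ F that contains at least n_i/8 points of S_i and satisfies dim U/F ≤ Ct_iλ(n_i/t_i). Moreover dim(U∩W_i) ≤ t_i + dim U/F. Applying (13) to (U∩W_i)+W_{i−1} gives r_i ≤ 2n_i/ρ_i ≤ Ct_iλ(n_i/t_i). This proves (14), and hence Theorem A. ∎

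## 8. Proof of Theorem C

We begin with a classical observation. Let L₁,L₂,L₃ be distinct coplanar lines, and let b ≠ b′ be points of L₂ on neither of the other two lines. Project L₁ to L₃ from b, and then back from b′. The resulting projectivity g of L₁ fixes L₁∩L₂ and L₁∩L₃. If the three lines are concurrent, then g is a nontrivial translation of L₁ minus the common point, so each orbit there has at least p points.

Suppose S has no two-point line and has rank at least 4. After intersecting S with a subspace, we may assume its rank is exactly 4. Put n = |S| and ε = n/p. We derive a contradiction when ε is below a sufficiently small absolute constant. In particular we may assume p > n > 3.

**Step 1: almost all pairs lie on three-point lines.** In a set with no two-point line, adjoining a new point of the set to a subspace at least doubles the number of points in that subspace. So every such set of rank 3 or 4 satisfies the hypothesis of Proposition 4(a). For S, that proposition and Σk_L(k_L−1) = n(n−1) give
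$$3n+\sum_Lk_L(k_L-3)\le4\varepsilon^2n^2.$$

Call a line *short* if it has exactly three points of S. Let h_x be the number of y ∈ S∖{x} for which the line xy is not short. The inequality shows that 1/n = O(ε²) and Σ_x h_x = O(ε²n²).

**Step 2: almost all triples span nine-point planes.** Let S_x be the projection of S from x ∈ S. It has rank 3 and no two-point line.

As in Kelly's argument [Ke], it has no three-point line either. Such a line would come from a plane whose points of S lie on exactly three lines through x. Taking b,b′ ∈ S, the translation g would preserve the points of S on L₁, which forces n ≥ p.

Proposition 4(a) for S_x now gives Σk(k−4) ≤ 6ε²n², where the sum is over its line sizes k ≥ 4. So O(ε²n²) ordered pairs of S_x lie on lines with at least five points. At most h_x points of S_x come from lines that are not short, and O(h_x n) ordered pairs lie on four-point lines through these points. Every other line of S_x comes from a plane with exactly nine points of S.

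Call a plane *small* if it is spanned by points of S and contains exactly nine of them. For fixed x, at most 2h_x n pairs (y,z) involve a line xy or xz that is not short. Of the other pairs, O(n) fail to span a plane with x, and the rest map at most four-to-one to ordered pairs of S_x. Summing over x, all but O(ε²n³) ordered triples of S span a small plane.

**Step 3: the structure of a small plane.** By the doubling property, a line in a small plane has at most four points of S. Suppose one has exactly four, and let y be one of them. The four lines joining any of the five outside points to these four points each contain exactly one further outside point. So the lines through y pair up the five outside points, which is impossible.

Thus the nine points form a Steiner triple system, and this must be the affine plane 𝔽₃². It has twelve lines and 432 ordered non-collinear triples.

Let L₁,L₂,L₃ be a parallel class of 𝔽₃², and take b,b′ ∈ S in the opening observation. Then g permutes the three points of S∩L₁ cyclically. Since p>3, the three lines are not concurrent, so they form a triangle. A non-identity projectivity has at most two fixed points. Hence:

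(∗) *The two vertices on L₁ are exactly the fixed points of a projectivity that cyclically permutes S∩L₁. In particular they depend only on S∩L₁, and not on the small plane.*

**Step 4: the contradiction.** There are at least (1−O(ε²))n⁴/432 pairs (Π,x) with Π a small plane and x ∈ S. There are O(ε²n³) pairs (L,x) with L short and L+x not a small plane, and each L lies in at most n small planes.

So for small ε there is a pair (Π,x) such that L+x is a small plane for each of the twelve lines L of Π. In particular x ∉ Π.

For y ∈ S∩Π, let y* be the third point of S on the line xy. Identify S∩(L+x) with 𝔽₃², with origin x. Then y* = −y, so the three points of L are sent to the points of a line L* in the same parallel class.

The nine points of Π are generated from three non-collinear ones by repeatedly taking third points. Hence all the y* lie in a single plane Π*. We have Π* ≠ Π, because y* ∉ Π. We also have x ∉ Π*, because Π*+x contains Π.

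The line M = Π∩Π* contains the point L∩L* for every L. Fix a parallel class L₁,L₂,L₃ of Π. Applying (∗) in both Π and L_i+x shows that L_i∩L_i* is a vertex of the triangle L₁L₂L₃.

So M contains a vertex on each side of this triangle. It therefore contains two vertices, and equals some L_i. Then Π* contains both L_i and L_i*, so Π* = L_i+x. This contradicts x ∉ Π*. ∎

## References

- [Ab] T. Abe, *Double points of free projective line arrangements*, arXiv preprint, November 2019.
- [BDSS] A. Bhattacharyya, Z. Dvir, S. Saraf, A. Shpilka, *Tight lower bounds for 2-query LCCs over finite fields*, FOCS 2011.
- [BDWY] B. Barak, Z. Dvir, A. Wigderson, A. Yehudayoff, *Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes*, STOC 2011.
- [BE] W. Bonnice, M. Edelstein, *Flats associated with finite sets in ℙ^d*, Nieuw Arch. Wisk. 15 (1967).
- [dBP] M. de Borbon, D. Panov, *The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections*, arXiv:2601.15430.
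- [DS] Z. Dvir, A. Shpilka, *Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits*, SIAM J. Comput. 36 (2007).
- [DSW] Z. Dvir, S. Saraf, A. Wigderson, *Improved rank bounds for design matrices and a new proof of Kelly's theorem*, Forum Math. Sigma 2 (2014).
- [GK] J. Geelen, M. E. Kroeker, *A Sylvester–Gallai-type theorem for complex-representable matroids*, arXiv:2212.03307.
- [Ha] S. Hansen, *A generalization of a theorem of Sylvester on the lines determined by a finite point set*, Math. Scand. 16 (1965).
- [HSW] J. Huh, B. Schröter, B. Wang, *Correlation bounds for fields and matroids*, J. Eur. Math. Soc. 24 (2022); arXiv:1806.02675.
- [Ke] L. M. Kelly, *A resolution of the Sylvester–Gallai problem of J.-P. Serre*, Discrete Comput. Geom. 1 (1986).
- [KL] M. E. Kroeker, B. Lund, *Ordinary lines, point degrees, and matroid density*, arXiv:2610.21415.
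- [La] A. Langer, *Logarithmic orbifold Euler numbers of surfaces with applications*, Proc. London Math. Soc. 86 (2003).
- [Le] M. Lewko, *A Szemerédi–Trotter theorem in arbitrary fields*, arXiv:2609.27023.
- [MX] C. Miao, R. Xie, *The Szemerédi–Trotter estimate in finite field with its applications*, arXiv:2609.35190.
- [SS] N. Saxena, C. Seshadhri, *From Sylvester–Gallai configurations to rank bounds: improved black-box identity test for depth-3 circuits*, J. ACM 60 (2013); arXiv:1002.0145.
- [WY] M. Wakefield, S. Yuzvinsky, *Derivations of an effective divisor on the complex projective line*, Trans. Amer. Math. Soc. 359 (2007).
- [Yo] M. Yoshinaga, *On the freeness of 3-arrangements*, Bull. London Math. Soc. 37 (2005).
- [Zi] G. M. Ziegler, *Multiarrangements of hyperplanes and their freeness*, Contemp. Math. 90 (1989).
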